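# Non-Bernoulli actions of free groups with the Haagerup property

Claude

*Autonomous unpublished manuscript*

**Abstract.** A question of Bowen is answered negatively: for every $2\le n<\infty$ the free group $\mathbf F_n$ has a free, mixing, solidly ergodic action, without weakly compact orbit factors and with Haagerup crossed product, that is not stably orbit equivalent to a Bernoulli shift of a free group. Additionally, by gluing rescaled copies of such an action, every countable subgroup of $\mathbf R_+^*$ is realized as the fundamental group of a solid II$_1$-factor $L^\infty(X)\rtimes\mathbf F_\infty$ having the Haagerup property.

## Introduction.

Dye [Dy] proved that all free ergodic probability measure preserving actions of $\mathbf Z$ are orbit equivalent. This fails for the nonabelian free groups, but much of it survives near the Bernoulli shifts. Bowen showed that all nontrivial Bernoulli shifts of $\mathbf F_n$ are orbit equivalent [B1], and that those of different finite ranks $n\geq 2$ are stably orbit equivalent [B2]. He later showed [B3] that every properly ergodic Markov chain over $\mathbf F_n$ with countably many states is orbit equivalent to a Bernoulli shift.

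The Bernoulli shifts of free groups have three properties that depend only on their orbits. They are solidly ergodic [CI], which means that every diffuse subalgebra of $L^\infty(X)$ has amenable relative commutant in the crossed product. They have no weakly compact orbit factors, and their crossed products have the Haagerup property [CSV]. In the list of problems in [B3], Bowen asked whether every free action of a free group with these three properties is orbit equivalent to a Bernoulli shift.

A related matter is the fundamental group $\mathcal F(M)$ of a II$_1$-factor. Popa [P1] proved that it can be any countable subgroup $\Sigma$ of $\mathbf R_+^*$. Ioana, Peterson and Popa [IPP] gave another construction, taking the free product of the amplifications $Q^s$, $s\in\Sigma$, of a suitable factor $Q$; the fundamental group then contains $\Sigma$ by the compression formula of Dykema and Rădulescu [DR]. With the Kurosh theorem of [HU] one can take $Q$ to be solid and to have the Haagerup property. However, these free products have no Cartan subalgebra [I].

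Popa and Vaes [PV1] realized every countable $\Sigma$, and many uncountable groups, by actions of $\mathbf F_\infty$. Their method rests on the relative property (T), which is incompatible with the Haagerup property of the crossed product. The Kurosh method does not carry over directly to such actions either, because a treeable equivalence relation has no rigid free product decomposition to appeal to.

In this paper we obtain the necessary rigidity from the behaviour of an orbit relation on weakly null sequences of functions. This is measured by a C\*-seminorm $\|\cdot\|_{\rm ess}$ on the convolution algebra of the relation.

In §1 we collect the facts we need about the field of Gaussian sequences on $\mathbf F_n$ with covariance $\theta^{|g|}$. In §2 we estimate $\|\cdot\|_{\rm ess}$ for Gaussian actions. We deduce that this field answers Bowen's question negatively whenever
$$(2n-1)^{-1/2}<\theta<1. \tag{1}$$
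The estimate uses the rotation of a Gaussian space into a second copy, as in Popa's spectral gap method [P2] and in [Bou]. The idea of comparing norms modulo compact operators is familiar from Ozawa's work [O].

In §3 we attach copies of this field, with masses running through $\Sigma$, to a hyperfinite relation. We show that $\|\cdot\|_{\rm ess}$ recognizes the attached copies. This gives, for every countable $\Sigma\subseteq\mathbf R_+^*$, a free ergodic action of $\mathbf F_\infty$ such that
$$\mathcal F\bigl(L^\infty(X)\rtimes\mathbf F_\infty\bigr)=\Sigma \tag{2}$$
and the crossed product is solid and has the Haagerup property. To our knowledge this is new even for $\Sigma=\{1\}$.

## §1. Gaussian Markov fields.

Let $\pi$ be an orthogonal representation of a countable group $\Gamma$ on a separable real Hilbert space $H$. We use the same symbols for the complexifications, and we write $\lambda$ for the regular representation. Let $X_\pi$ denote the Gaussian $\Gamma$-space of the *infinite multiple* $H\otimes\ell^2$. Thus $X_\pi$ is generated by centered Gaussian variables $G(v)$, $v\in H\otimes\ell^2$, with covariance $\langle v,w\rangle$. We have
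$$L^2(X_\pi)=\mathfrak F=\mathbf C\oplus\mathfrak F_0,$$
the symmetric Fock space. Splitting off one tensor factor gives an equivariant embedding
$$\mathfrak F_0\subseteq\mathfrak F\otimes H\otimes\ell^2. \tag{3}$$

Now let $\Gamma=\mathbf F_n$ with $2\le n<\infty$. We view $\Gamma$ as a tree in which $g$ is adjacent to $gs$, for $s$ a generator or the inverse of one. Given $\theta_1,\dots,\theta_n\in[0,1)$, let $K(g)$ be the product of the $\theta_i$ over the letters of the reduced word $g$. This function is positive definite (cf. [Ha]), so $K(g)=\langle\pi(g)\xi,\xi\rangle$ for a representation $\pi$ with cyclic vector $\xi$. Write $\xi_g=\pi(g)\xi$.

For $g\ne e$, let $g^-$ be $g$ without its last letter, and let $\theta_g$ be the parameter of that letter. The vectors
$$e_e=\xi,\qquad e_g=(1-\theta_g^2)^{-1/2}(\xi_g-\theta_g\xi_{g^-})\quad(g\neq e)$$
form an orthonormal basis. Hence the sequences $(G(\xi_g\otimes\delta_k))_{k\geq1}$, $g\in\Gamma$, form a Markov chain indexed by the tree. We call $X_\pi$ a *Gaussian Markov field*. When all parameters equal $\theta$, we write $K_\theta$, $\pi_\theta$ and $X_\theta$. In particular, $X_0$ is the Bernoulli shift with atomless base.

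Put $q=2n-1$ and $c(r)=r^{-1}+qr$. Let $A\in\mathbf C\Gamma$ be the sum of the generators and their inverses. Recall that $\|\lambda(A)\|=2\sqrt q=c(q^{-1/2})$, and note that $c$ is strictly increasing on $[q^{-1/2},1]$. The first lemma is essentially classical (see [PS], and [KS] for the threshold).

**Lemma 1.1.** *Suppose that (1) holds, and let $\pi=\pi_\theta$.*

(i) *$\|\pi(A)\|=c(\theta)$, and $c(\theta)$ is an isolated eigenvalue of $\pi(A)$.*

(ii) *There is $c'<c(\theta)$ such that $\|(\pi\otimes\pi\otimes\rho)(A)\|\le c'$ for every unitary representation $\rho$.*

*Proof.* For $0<r\le 1$ we have $A*K_r\le c(r)K_r$ pointwise, and so $\sum_gA^k(g)K_r(g)\le c(r)^k$. Consequently $A$ has norm at most $c(r)$ in any representation having a total set of vectors whose diagonal coefficients are $O(K_r)$. This gives $\|\pi(A)\|\le c(\theta)$. It also gives (ii), on taking $r=\max(\theta^2,q^{-1/2})$ and the vectors $\xi_g\otimes\xi_h\otimes w$.

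Let $v_j=(q\theta)^{-j}\sum_{|g|=j}\xi_g$. For $j\ge2$,
$$v_{j+1}-v_j=(q\theta)^{-j-1}\sqrt{1-\theta^2}\sum_{|g|=j+1}e_g,\qquad \pi(A)v_j=q\theta\, v_{j+1}+\theta^{-1}v_{j-1}.$$
Since $q\theta^2>1$, the $v_j$ converge to a vector $v$. It satisfies $\langle v,\xi\rangle>0$ and $\pi(A)v=c(\theta)v$.

Finally, for each letter $s$ we have $\pi(s)e_g=e_{sg}$ unless $g\in\{e,s^{-1}\}$. Thus $\pi(A)$ is a finite rank perturbation of $\lambda(A)$, and the eigenvalue $c(\theta)>2\sqrt q$ is isolated. $\square$

Recall that a tracial von Neumann algebra has the *Haagerup property* if its identity map is a pointwise $\|\cdot\|_2$-limit of trace-preserving unital completely positive maps that are compact on $L^2$. This property passes to corners and to closures of increasing unions [J]. For Bernoulli shifts the next lemma is contained in [CSV].

**Lemma 1.2.** *Let $X$ be the product of finitely many Gaussian Markov fields and an invariant Markov chain over $\mathbf F_n$ with finitely many states. Then $M=L^\infty(X)\rtimes\mathbf F_n$ has the Haagerup property.*

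*Proof.* Fix $m\in\mathbf N$ and $p,r\in(0,1)$. At each vertex, observe the state of the finite chain and the first $m$ coordinates of each Gaussian field. For a subtree $C\ni e$, let $P_C$ be the conditional expectation onto the observations at the vertices of $C$. By the Markov property, $P_CP_{C'}=P_{C\cap C'}$.

For a finite subtree $D\ni e$, let $L_D$ be the orthogonal complement, in the range of $P_D$, of the ranges of the $P_{D'}$ with $D'\subsetneq D$. The spaces $L_D$ are mutually orthogonal, and $P_C$ is the projection onto $\bigoplus_{D\subseteq C}L_D$.

Let $O_r$ be the Ornstein–Uhlenbeck operator, which multiplies the $d$-th Gaussian chaos by $r^d$. It is an equivariant Markov operator commuting with every $P_C$. It is compact on $L_D$, because only finitely many Gaussian variables and finitely many configurations of the finite chain are involved.

Let $\Omega$ be the space of Bernoulli bond percolation on the tree with parameter $p$, and let $C(\omega)$ be the cluster of $e$. In $L^\infty(\Omega\times X)\rtimes\mathbf F_n$, consider the elements $fu_g$ such that $f(\omega,\cdot)$ lies in the range of $P_{C(\omega)}$ and vanishes unless $g\in C(\omega)$. They span a unital $*$-algebra; let $N$ be its weak closure. The map
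$$\Phi(fu_g)=E_ME_N\bigl(O_r(f)u_g\bigr)=\Bigl(\int_\Omega 1_{\{g\in C(\omega)\}}P_{C(\omega)}O_rf\,d\omega\Bigr)u_g$$
is unital, completely positive and trace-preserving on $M$.

On $L_Du_g$ the map $\Phi$ equals $p^kO_r$, where $k$ is the number of edges of the smallest subtree containing $D$ and $g$. It vanishes on the orthogonal complement of these spaces. Each $k$ arises from only finitely many pairs $(D,g)$, so $\Phi$ is compact. It tends strongly to the identity as $m\to\infty$ and $p,r\to1$. $\square$

## §2. The essential norm and Bowen's question.

Let $\mathcal R$ be a countable measure preserving equivalence relation on a standard $\sigma$-finite space $(X,\mu)$. Let $\mathbf C\mathcal R$ be the $*$-algebra of bounded kernels on $\mathcal R$ supported on finitely many graphs of partial isomorphisms whose domains have finite measure.

By a *bundle* we mean a unitary representation of $\mathcal R$, thought of as a measurable field of Hilbert spaces depending only on the class of the point. The algebra $\mathbf C\mathcal R$ acts on the square integrable sections of a bundle by
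$$(a\eta)(x)=\sum_ya(x,y)\eta(y).$$
The trivial bundle gives the action on $L^2(X)$. The bundle $\ell^2([x])$ gives the regular representation, which we again denote by $\lambda$. If $\mathcal R$ comes from a free action of $\Gamma$, then each unitary representation $\rho$ of $\Gamma$ gives a bundle. We write $\rho^X$ for the resulting representation on $L^2(X)\otimes H_\rho$, in which $\Gamma$ acts diagonally.

Fix a free ultrafilter $\mathcal U$ on $\mathbf N$. Consider the sequences $(f_k)$ that are bounded in both $L^2(X)$ and $L^4(X)$ and tend weakly to $0$ along $\mathcal U$, with the inner product $\lim_{\mathcal U}\langle f_k,f_k'\rangle$. After separation and completion we obtain a $*$-representation of $\mathbf C\mathcal R$. Let $\|a\|_{\rm ess}$ be the norm of $a$ in this representation. It is preserved by isomorphisms of relations, including those that multiply the measure by a constant.

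Suppose that the projections $e_j\in L^\infty(X)$ tend strongly to $1$. Hölder's inequality and the $L^4$ bound give
$$\|a\|_{\rm ess}=\sup_j\|ae_j\|_{\rm ess}, \tag{4}$$
and the same formula holds for the norm in any bundle. For a free action, the $e_j$ can be chosen so that $ae_j$ is a finite sum $\sum_ga_gu_g$ with $a_g\in L^\infty(X)$.

We say that $\mathcal R$ is *essentially tempered* if $\|a\|_{\rm ess}\le\|\lambda(a)\|$ for all $a\in\mathbf C\mathcal R$. As $*$-homomorphisms are completely contractive, the same inequality then holds for matrices over $\mathbf C\mathcal R$. The property therefore passes to finite amplifications and to restrictions. Hence it is an invariant of stable orbit equivalence for ergodic probability measure preserving actions.

In the next two statements, $X'$ is a probability $\Gamma$-space, the action on $X=X'\times X_\pi$ is free, and $\mathcal R$ is its orbit relation. Operators on $L^2(X)$ are applied to Hilbert space valued functions by tensoring with the identity.

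**Lemma 2.1.** *Given $\varepsilon>0$ and a finite set $F\subseteq\mathbf C\mathcal R$, there is an isometry*
$$V=V_0\oplus W:L^2(X)\to L^2(X)\oplus\bigl(L^2(X)\otimes\mathfrak F_0\bigr)^{\oplus2}$$
*with the following properties.*

(i) *$V_0=1\otimes T_0$, where $T_0$ is a compact self-adjoint Markov operator on $L^2(X_\pi)$.*

(ii) *$\|(Va-aV)f\|_2\le\varepsilon\|f\|_4$ for all $a\in F$, all separable Hilbert spaces $L$ and all $f\in L^4(X;L)$.*

*Proof.* Suppose first that each $a\in F$ is a finite sum $\sum_g a_gu_g$. For a positive contraction $T$ on $H\otimes\ell^2$, the isometry $J_T=(T,\sqrt{1-T^2})$ induces a trace-preserving embedding
$$\beta_T:L^\infty(X)\to L^\infty(X\times X_\pi),$$
which is the identity on $L^\infty(X')$. Corresponding to
$$L^2(X\times X_\pi)=L^2(X)\oplus\bigl(L^2(X)\otimes\mathfrak F_0\bigr),$$
write $\beta_T=O_T\oplus\beta_T^0$. Here $O_T$ is the second quantization of $T$, a Markov operator. We have
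$$(\beta_Ta-a\beta_T)f=\sum_g(\beta_T(a_g)-a_g)\,\beta_T(u_gf)+\sum_ga_g(\beta_Tu_g-u_g\beta_T)f. \tag{5}$$
The first sum has $L^2$-norm at most $\|f\|_4\sum_g\|\beta_T(a_g)-a_g\|_4$, and the last factor tends to $0$ as $T\to1$ strongly. On the $d$-th chaos, the operator $\beta_Tu_g-u_g\beta_T$ has norm at most $d\,\|J_Tg-gJ_T\|$, where $g$ acts through the appropriate multiple of $\pi$.

When $T$ is a scalar $r$, the second sum in (5) vanishes. Fix $r<1$ such that
$$\|(\beta_ra-a\beta_r)f\|_2\le\tfrac\varepsilon2\|f\|_4\qquad(a\in F).$$
Next let $T$ run through a finite rank approximate unit that is quasicentral for the representation of $\Gamma$ (see [A]). Then $\|J_Tg-gJ_T\|\to0$ for each $g$. Since $\sup_d dr^d<\infty$ and $O_r$ is contractive on $L^4(X;L)$, formula (5) gives a finite rank $T$ such that
$$\|(\beta_Ta-a\beta_T)O_rf\|_2\le\tfrac\varepsilon2\|f\|_4\qquad(a\in F).$$
Take $V=(\beta_T\oplus1)\beta_r$. Then (ii) holds. Moreover, $V_0=O_{rT}$ has finite rank and norm at most $r^d$ on the $d$-th chaos of $X_\pi$, which gives (i).

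For a general $a$, choose a projection $e\in L^\infty(X)$ of small measure such that $a(1-e)$ is a finite sum. Apply the above to $a(1-e)$ and $e$, and use
$$\|ef\|_2\le\|e\|_4\|f\|_4,\qquad \|eVf\|_2\le\|ef\|_2+\|(Ve-eV)f\|_2.\qquad\square$$

**Proposition 2.2.** *Suppose that $X'$ is a point, or that the action on $X'$ is free and its orbit relation is essentially tempered. Then*
$$\|a\|_{\rm ess}\le\max\bigl(\|\pi^X(a)\|,\|\lambda(a)\|\bigr)\qquad(a\in\mathbf C\mathcal R).$$

*Proof.* By (4), we may assume that $a=\sum_g a_gu_g$ is a finite sum. We first show that
$$\|\mathfrak F_0^X(a)\|\le\|\pi^X(a)\|. \tag{6}$$
Since the multiplicity is infinite, there is an equivariant isomorphism $X\times X_\pi\to X$ that is the identity on $X'$ and on the first $m$ copies of $H$. Let $U_m:L^2(X)\otimes\mathfrak F\to L^2(X)$ be the corresponding unitary. Then $U_m^*a_gU_m\to a_g\otimes1$ strongly. Hence $(U_m\otimes1)^*\pi^X(a)(U_m\otimes 1)$ tends strongly to $(\mathfrak F\otimes\pi)^X(a)$, and (6) follows from (3).

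Let $(f_k)$ be $L^4$-bounded and weakly null along $\mathcal U$. Take $V$ from Lemma 2.1, with $F=\{a\}$. We claim that
$$\lim_{\mathcal U}\|aV_0f_k\|_2\le\|\lambda(a)\|\lim_{\mathcal U}\|V_0f_k\|_2. \tag{7}$$
If $X'$ is a point, both sides vanish by compactness.

Otherwise, let $Q$ be the projection of $L^2(X_\pi)$ onto the span of finitely many bounded orthonormal functions $l_1,\dots,l_d$. Then
$$(1\otimes Q)V_0f_k=\sum_if_{k,i}\otimes l_i,$$
and each sequence $(f_{k,i})_k$ is $L^4$-bounded and weakly null on $X'$. The compression of $a^*a$ by $1\otimes Q$ is a $d\times d$ matrix $b$ over the algebraic crossed product of $X'$. Moreover, $\lambda(b)$ is a compression of $\lambda(a^*a)$, so its norm is at most $\|\lambda(a)\|^2$. The hypothesis on $X'$ now gives (7) with $(1\otimes Q)V_0$ in place of $V_0$. Since $\|QT_0-T_0\|$ can be made arbitrarily small, (7) follows.

Finally,
$$\|af_k\|_2=\|Vaf_k\|_2\le\bigl(\|aV_0f_k\|_2^2+\|aWf_k\|_2^2\bigr)^{1/2}+\varepsilon\|f_k\|_4.$$
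Apply (6) and (7), and let $\varepsilon\to0$. $\square$

Taking $\pi=\lambda$ and $X'$ a point, we see that Bernoulli shifts with atomless base are essentially tempered. By the theorems of Bowen [B1, B3] recalled in the introduction, so are all nontrivial Bernoulli shifts of free groups. So too are all free ergodic Markov chains over $\mathbf F_n$ with finitely many states.

A positive definite kernel $K$ on $\mathcal R$ with $K(x,x)=1$ defines a bundle. Its fibre over a class is spanned by unit vectors $\xi_y$, for $y$ in that class, with $\langle\xi_y,\xi_z\rangle=K(y,z)$. Let $\Pi_K$ be the corresponding representation of $\mathbf C\mathcal R$. The sections
$$x\mapsto h(x)\xi_{\varphi(x)} \tag{8}$$
form a total set, where $\varphi$ is a partial isomorphism of $\mathcal R$ with domain of finite measure and $h$ is a bounded function on that domain.

Recall that a II$_1$-factor is *solid* if all its diffuse subalgebras have amenable relative commutant.

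**Lemma 2.3.** *Suppose that $K\ge0$, that $\sum_yK(x,y)^k$ is bounded for some $k\in\mathbf N$, and that*
$$\|a\|_{\rm ess}\le\max\bigl(\|\Pi_K(a)\|,\|\lambda(a)\|\bigr)\qquad(a\in\mathbf C\mathcal R).$$
*Let $U\subseteq X$ have finite measure, and let $M=L(\mathcal R|_U)$. Then $B'\cap M$ is amenable for every diffuse $B\subseteq L^\infty(U)$. If $\mathcal R|_U$ comes from a free ergodic action of a free group, then $M$ is solid.*

*Proof.* We have $B'\cap M=L(\mathcal S)$, where $\mathcal S$ is the largest subrelation of $\mathcal R|_U$ leaving the functions in $B$ invariant. Suppose that $\mathcal S$ is not hyperfinite. By the isoperimetric criterion of Kaimanovich [Ka], it contains a graph of bounded degree, on a non-null set $U_0$, whose components have isoperimetric constants bounded away from $0$. A symmetric lazy random walk on this graph is a Markov kernel $a$ on $U_0$ with $\|\lambda(a)\|<1$.

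For $\eta$ as in (8), Jensen's inequality and the bound $a^j(x,y)\le\|\lambda(a)\|^j$ give
$$|\langle a^j\eta,\eta\rangle|\le\|h\|_\infty^2\int\Bigl(\sum_ya^j(x,y)K(\varphi x,\varphi y)^k\Bigr)^{1/k}d\mu(x)\le C\|\lambda(a)\|^{j/k},$$
where $x$ and $y$ range over the domain of $\varphi$. Hence $\|\Pi_K(a)\|<1$, and so $\|a\|_{\rm ess}<1$. On the other hand, let $w\in B$ be a Haar unitary. The functions $1_{U_0}w^j$ are bounded, weakly null and fixed by $a$. This is a contradiction.

Now suppose that $M$ is a crossed product by a free group and is not solid. Then there is a diffuse abelian $B\subseteq M$ such that $Q=B'\cap M$ is not amenable. We may assume that $Q$ has no amenable direct summand: cut by a suitable central projection of $Q$ of trace $1/d$, and embed the result diagonally in $M$.

By [PV2, Theorem 1.6], an amenable subalgebra of $M$ with nonamenable normalizer intertwines into $L^\infty(U)$. Thus there are a projection $p\in B$, a normal $*$-homomorphism $\psi:Bp\to L^\infty(U)$ and a nonzero partial isometry $v\in pM\psi(p)$ such that $xv=v\psi(x)$ for $x\in Bp$. Then $vv^*\in Q$, and $v^*Qv$ commutes with the diffuse algebra $\psi(Bp)$. By the first part, applied to the support of $\psi(p)$, a nonzero corner of $Q$ is amenable. This is again a contradiction. $\square$

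We recall a definition of Ozawa and Popa [OP]. A trace-preserving action of a group $\Lambda$ on an abelian algebra $B$ is *weakly compact* if there is a net of unit vectors $\eta_i\in L^2(B\,\overline\otimes\, B)_+$ such that:

- both marginals of $\eta_i^2$ equal the trace;
- $\|\eta_i-(w\otimes\bar w)\eta_i\|_2\to0$ for every unitary $w\in B$;
- $\|\eta_i-(\gamma\otimes\gamma)\eta_i\|_2\to0$ for every $\gamma\in\Lambda$.

Statement (iii) below excludes diffuse weakly compact factors for every action, free or not, having the same orbits as the given one.

**Theorem 2.4.** *Let $2\le n<\infty$ and $(2n-1)^{-1/2}<\theta<1$. The action of $\mathbf F_n$ on $X=X_\theta$ is free and mixing. Let $\mathcal R$ be its orbit relation.*

(i) *$L^\infty(X)\rtimes\mathbf F_n$ has the Haagerup property.*

(ii) *The action is solidly ergodic, and $L^\infty(X)\rtimes\mathbf F_n$ is solid.*

(iii) *If a subgroup $\Lambda$ of the full group generates $\mathcal R$ and normalizes a diffuse subalgebra $B\subseteq L^\infty(X)$, then its action on $B$ is not weakly compact.*

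(iv) *The action is not stably orbit equivalent to a Bernoulli shift of any free group.*

*Proof.* The action is mixing because $K_\theta$ vanishes at infinity. It is therefore free, since $\mathbf F_n$ is torsion free. Statement (i) is Lemma 1.2. Since $K_\theta^k$ is summable for large $k$, statement (ii) follows from Proposition 2.2 and Lemma 2.3.

For (iv), let $v$ be the eigenvector of Lemma 1.1. The functions $f_k=G(v\otimes\delta_k)$ are $L^4$-bounded and weakly null, and $Af_k=c(\theta)f_k$. Hence
$$\|A\|_{\rm ess}\ge c(\theta)>\|\lambda(A)\|,$$
so $\mathcal R$ is not essentially tempered.

Suppose that (iii) fails, and let $(\eta_i)$ be a net as in the definition. View $\eta_i$ as a function from $X$ to the unit sphere of $L^2(X)$, and also as a Hilbert–Schmidt operator. If $e_1,\dots,e_d\in B$ is a partition of unity into projections, then averaging over the unitaries $\sum_j\pm e_j$ shows that
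$$\Bigl\|\eta_i-\sum_j(e_j\otimes e_j)\eta_i\Bigr\|_2\to0.$$
Thus the operator norm of $\eta_i$ is asymptotically at most $\max_j\|e_j\|_2$. As $B$ is diffuse, this operator norm tends to $0$. Consequently $\|V_0\eta_i\|_2\to0$ for every compact operator $V_0$.

Take $W$ from Lemma 2.1, and consider the positive functionals $T\mapsto\langle TW\eta_i,W\eta_i\rangle$ on the bounded operators of $L^2(X)\otimes\mathfrak F_0^{\oplus2}$. Pass to a limit point, first in $i$, and then as $F$ increases and $\varepsilon\to0$. By Lemma 2.1(ii), we obtain a state $\phi$ that equals the integral on $L^\infty(X)$ and is invariant under conjugation by $\Lambda$.

Let $g\in\mathbf F_n$. Choose a countable partition $(p_j)$ of $X$ such that $g$ agrees on $p_j$ with some $\gamma_j\in\Lambda$. Since $\phi$ is normal on $L^\infty(X)$, for every $T$ commuting with $L^\infty(X)$ we have
$$\phi(u_gTu_g^*)=\sum_j\phi(u_{\gamma_j}p_jTu_{\gamma_j}^*)=\sum_j\phi(p_jT)=\phi(T).$$
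Thus the representation $\rho=\mathfrak F_0^{\oplus2}$ has a conjugation invariant state. By [Be], $\rho\otimes\bar\rho$ has almost invariant vectors, and then so do all its tensor powers. But for large $k$ the representation $\pi_\theta^{\otimes k}$ is contained in a multiple of $\lambda$. By (3), so is $(\rho\otimes\bar\rho)^{\otimes k}$. This contradicts the nonamenability of $\mathbf F_n$. $\square$

The same obstruction shows that Bowen's theorem on Markov chains does not survive inverse limits.

**Corollary 2.5.** *Consider the symmetric $\{\pm1\}$-valued Markov chain over $\mathbf F_n$ whose correlation along each edge is $\theta$, where (1) holds. All its finite diagonal powers are orbit equivalent to a Bernoulli shift of $\mathbf F_n$. Its infinite diagonal power is not stably orbit equivalent to one.*

*Proof.* The first statement is a case of [B3]. The spins have covariance $K_\theta$, so the vectors $v_j$ in the proof of Lemma 1.1 are realized by bounded functions of mean zero. Evaluating $v_j$ in the $k$-th copy of the chain gives a bounded weakly null sequence. Hence, for the infinite power,
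$$\|A\|_{\rm ess}\ge\lim_j\frac{\|\pi_\theta(A)v_j\|}{\|v_j\|}=c(\theta)>\|\lambda(A)\|.\qquad\square$$

## §3. Prescribed fundamental groups.

Fix a countable subgroup $\Sigma\subseteq\mathbf R_+^*$ and a number $\theta\in(3^{-1/2},1)$. We use a family of pieces whose masses form a $\Sigma$-invariant list, as in the free products of [DR] and [IPP]. The pieces are glued independently, as in the coinduced actions of [B1].

Let $I=\Sigma\times\mathbf N$, and put $m(s,k)=s$. Let $\mathcal H$ be an ergodic hyperfinite measure preserving relation on an atomless space $(Z,\nu)$ of infinite measure. Choose a partition $Z=\bigsqcup_{i\in I}Z_i$ with $\nu(Z_i)=m(i)$. We say that the points of $Z_i$ have *type* $i$.

We construct a random rooted configuration, whose vertices carry labels in $Z$, by the following rules.

1. Choose the label of the root according to $\nu$. Include the whole $\mathcal H$-class of this label as a set of vertices.
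2. Through each vertex that is not yet in a block, attach a new *block*, that is, a copy of the Cayley tree of $\mathbf F_2=\langle a_1,a_2\rangle$. If that vertex has type $i$, give the other vertices of the block independent labels with distribution $\nu|_{Z_i}/m(i)$.
3. Through each of these new vertices, attach the $\mathcal H$-class of its label. Then return to rule 2.

Finally, equip each block with an independent copy of the Gaussian Markov field $X_\theta$ of $\mathbf F_2$.

Every vertex lies in exactly one $\mathcal H$-class and one block, and these sets are arranged in a tree. All vertices of a block have the same type. Almost surely, distinct vertices have distinct labels.

Let $(Y,\mu)$ be the resulting $\sigma$-finite space of rooted configurations, and let $\mathcal R$ be the relation given by moving the root. Let $\mathcal E\subseteq\mathcal R$ be given by moving the root within its block. Write $Y_i$ for the set where the root has type $i$, so that $\mu(Y_i)=m(i)$. For $J\subseteq I$, put $Y_J=\bigcup_{i\in J}Y_i$ and $Z_J=\bigcup_{i\in J}Z_i$.

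Define a kernel on $\mathcal R$ by
$$K(y,z)=\begin{cases}\theta^{d}&\text{if $y$ and $z$ are at distance $d$ in the same block,}\\0&\text{otherwise,}\end{cases}$$
and put $\Pi=\Pi_K$. The fibre of $\Pi$ over a class is the orthogonal sum $\bigoplus_EH_E$, where $E$ runs through the blocks of the class and $H_E$ is spanned by the $\xi_z$, $z\in E$.

**Lemma 3.1.** *Let $J\subseteq I$ be finite with $|J|\ge2$. Let $\mathcal R_J$ be the relation on $Y_J$ generated by moves within blocks and within $\mathcal H$-classes, between vertices whose types lie in $J$. Then $\mathcal R_J$ is the orbit relation of a free action of $\mathbf F_3$. With the normalized measure, this action is the product of*

(a) *a free ergodic Markov chain with state space $J$,*

(b) *the Gaussian Markov field with parameters $(\theta,\theta,0)$, formed by the fields on the blocks,*

(c) *a Bernoulli shift with atomless base.*

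*Proof.* By Dye's theorem, $\mathcal H|_{Z_J}$ is generated by a transformation $a_3$ conjugate to the Bernoulli shift on $(J\times[0,1])^{\mathbf Z}$. Here $J$ has weights proportional to $m$. Conjugating by an element of the full group, we arrange that the type of a point is its $J$-coordinate at time $0$. The transformations $a_1,a_2,a_3$ then give a free action of $\mathbf F_3$ on $Y_J$ with orbit relation $\mathcal R_J$.

In these coordinates, the label of a vertex is the list of types and numbers in $[0,1]$ along its $a_3$-line. The rules of the construction say that the types are constant on cosets of $\mathbf F_2$ and are independent and identically distributed on different cosets. They also say that the numbers are independent and uniform. The types form a Markov chain. It is ergodic because $\mathbf F_3/\mathbf F_2$ is infinite, and free because each $g\ne e$ moves infinitely many cosets. This gives (a), and the fields on the blocks give (b).

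It remains to account for the branches attached at the points of the $\mathcal H$-classes whose types are not in $J$. By ergodicity, $Z\setminus Z_J$ is the disjoint union of the ranges of a sequence of partial isomorphisms $\varphi_l$ of $\mathcal H$, each with domain $Z_J$. To a vertex with label $z$, assign the branches attached at the points $\varphi_l(z)$.

Given the data already described, these sequences of branches are independent, and each has an atomless distribution depending only on $z$. Each can therefore be coded bijectively, and measurably in $z$, by a uniform variable. These variables, together with the numbers above, give (c). $\square$

The relation $\mathcal R$ is the increasing union of the $\mathcal R_J$, so it preserves $\mu$. The action of $\mathbf F_2$ on $Y_i$ is the product of $X_\theta$ and a Bernoulli shift, because the labels and branches at the vertices of a block are independent and identically distributed. Hence the sets $Y_i$ are the ergodic components of $\mathcal E$. Since $\mathcal H$ is ergodic, so is $\mathcal R$.

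**Lemma 3.2.** *For all $a\in\mathbf C\mathcal R$,*
$$\|\Pi(a)\|\le\|a\|_{\rm ess}\le\max\bigl(\|\Pi(a)\|,\|\lambda(a)\|\bigr).$$

*Proof.* For the second inequality, (4) allows us to assume that $a\in\mathbf C\mathcal R_J$ for some finite $J$. Let $\pi$ be the representation of $\mathbf F_3$ with parameters $(\theta,\theta,0)$. The chain in Lemma 3.1(a) is essentially tempered, so Proposition 2.2 applies with the representation $\pi\oplus\lambda$. The bundle of $\pi$ is spanned by the $\xi_z$ with $z$ in the $\mathcal R_J$-class, and is thus a subbundle of the restriction of $\Pi$ to $\mathcal R_J$. The inequality follows.

For the first inequality, let $G_k(y)$ be the $k$-th coordinate of the Gaussian field at the root of $y$. Given a finite sum $\eta=\sum_lh_l\,\xi_{\varphi_l(\cdot)}$ of sections of the form (8), put
$$f_k=\sum_lh_l\cdot (G_k\circ\varphi_l).$$
This sequence is bounded in $L^2$ and in $L^4$. Outside a set of small measure, each $\varphi_l$ is given piecewise by finitely many elements of the group $\mathbf F_3$ acting on some $Y_J$. Moreover, the $k$-th coordinates of the Gaussian fields are asymptotically independent of any fixed function. Therefore $f_k\to0$ weakly and $\|f_k\|_2\to\|\eta\|_2$.

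The sequence $af_k$ is obtained in the same way from $\Pi(a)\eta$. Hence $\|\Pi(a)\eta\|_2\le\|a\|_{\rm ess}\|\eta\|_2$. $\square$

Let $\Delta$ be an automorphism of $\mathcal R$ that multiplies the measure by a constant. Put $\mathcal E'=\Delta(\mathcal E)$ and $Y_i'=\Delta(Y_i)$, and let $\Pi'$ be the representation obtained by transporting $K$ by $\Delta$. Lemma 3.2 gives
$$\|(\Pi\oplus\lambda)(a)\|=\max\bigl(\|a\|_{\rm ess},\|\lambda(a)\|\bigr)=\|(\Pi'\oplus\lambda)(a)\|. \tag{9}$$

**Lemma 3.3.** *For every $i\in I$ there are $i'\in I$ and a measurable assignment $D\mapsto j(D)$ with the following property. It associates to almost every $\mathcal E'$-class $D\subseteq Y'_{i'}$ an $\mathcal E$-class $j(D)\subseteq Y_i$ lying in the same $\mathcal R$-class.*

*Proof.* Let $A\in\mathbf C\mathcal R$ be the adjacency kernel of the blocks in $Y_i$, and put $c=\theta^{-1}+3\theta$. We first locate the top of the spectrum of $\Pi(A)$. Write $E(y)$ for the block of $y$. The sections over $Y_i$ split into two $A$-invariant subspaces: those with $\eta(y)\in H_{E(y)}$, and those with $\eta(y)\perp H_{E(y)}$.

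Every block other than $E(y)$ hangs at a unique vertex $z$ of $E(y)$. Let $H^z$ be the sum of the spaces $H_E$ over the blocks hanging at $z$. By invariance of the measure, the second subspace is
$$\int^\oplus_{Y_i}\ell^2(E(z))\otimes H^z\,d\mu(z),$$
with $A$ acting on the first tensor factor. There $A$ has norm $2\sqrt3<c$.

The first subspace is $L^2(Y_i)\otimes H_{\pi_\theta}$, with the diagonal action of $\mathbf F_2$. By (3), the representation on $L^2(Y_i)\ominus\mathbf C$ is contained in the sum of a representation $\pi_\theta\otimes\rho$ and a multiple of the regular one.

It now follows from Lemma 1.1 that $(\Pi\oplus\lambda)(A)$ has norm $c$ and that $c$ is an isolated point of its spectrum. The corresponding spectral projection $P$ belongs to the C\*-algebra generated by this operator, and its range lies in the first subspace. Consequently
$$PbP=0\quad\text{for every $b\in\mathbf C\mathcal R$ supported on }(\mathcal R|_{Y_i})\setminus\mathcal E. \tag{10}$$

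By (9), the C\*-algebras generated by $\Pi\oplus\lambda$ and $\Pi'\oplus\lambda$ are canonically isomorphic. Let $P'\ne0$ be the image of $P$. It lies in the summand $\Pi'$, since $\|\lambda(A)\|<c$. It satisfies (10), and
$$P'=\lim_{k\to\infty}\Bigl(\frac{c+\Pi'(A)}{2c}\Bigr)^k .$$

Call a vector in a fibre of $\Pi'$ *positive* if it lies in the closed convex cone generated by the vectors $\xi'_z$. Sections with positive values form a total set, and the formula for $P'$ shows that $P'$ preserves them. Hence there is a nonzero section $\eta=P'\eta$ with positive values, and it is supported on $Y_i$. By (10),
$$\langle\eta(y),\eta(z)\rangle=0\quad\text{for almost all }(y,z)\in(\mathcal R|_{Y_i})\setminus\mathcal E. \tag{11}$$

Let $D$ be an $\mathcal E'$-class. The triangle inequality in the tree $D$ gives
$$\langle v,w\rangle\ge\langle v,\xi'_z\rangle\langle\xi'_z,w\rangle$$
for positive $v,w\in H'_D$ and $z\in D$. Taking $w=\xi'_{z'}$, we see that a nonzero positive $v$ has strictly positive inner product with every $\xi'_{z'}$, $z'\in D$. Using the inequality once more, we see that two nonzero positive vectors of $H'_D$ are never orthogonal.

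By (11), therefore, the points $y$ for which $\eta(y)$ has a nonzero component in $H'_D$ all lie in a single $\mathcal E$-class. If there are such points, call this class $j(D)$. The union of the classes $D$ on which $j$ is defined is measurable and $\mathcal E'$-invariant. It is not null, because its $\mathcal R$-saturation contains the support of $\eta$. Hence it contains one of the ergodic components $Y'_{i'}$. $\square$

We use two theorems of Gaboriau [G]. The first is that a treeing attains the cost of its relation. The second is that the cost minus the measure of the underlying space is unchanged on restricting to a complete section.

**Theorem 3.4.** *For every countable subgroup $\Sigma\subseteq\mathbf R_+^*$ there is a free ergodic probability measure preserving action of $\mathbf F_\infty$ on a space $X$ such that $M=L^\infty(X)\rtimes\mathbf F_\infty$ is solid and has the Haagerup property, and such that both $M$ and the orbit relation have fundamental group $\Sigma$.*

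*Proof.* Choose $i\in I$ with $m(i)=1$. Put $X=Y_i$ and $M=L(\mathcal R|_X)$.

Choose a measurable retraction $\psi:Y\to X$ that moves the root within its $\mathcal H$-class. Take a treeing of the moves within $\mathcal H$-classes on $X$, and add the edges $(\psi y,\psi a_1y)$ and $(\psi y,\psi a_2y)$, $y\in Y$. The result is a treeing of $\mathcal R|_X$, of cost $1+2\mu(Y)=\infty$. By Hjorth's theorem [Hj], an ergodic treeable relation of infinite cost is generated by a free action of $\mathbf F_\infty$. Thus $M=L^\infty(X)\rtimes\mathbf F_\infty$.

Lemmas 3.2 and 2.3 show that $M$ is solid. Moreover, $M$ is generated by the increasing family of algebras $1_XL(\mathcal R_J)1_X$, for finite $J\ni i$. Each of these has the Haagerup property by Lemmas 3.1 and 1.2. Hence so does $M$.

By [PV2, Theorem 1.2], $L^\infty(X)$ is the unique Cartan subalgebra of $M$ up to unitary conjugacy. Therefore $\mathcal F(M)=\mathcal F(\mathcal R|_X)$. This group consists of the constants by which automorphisms of $\mathcal R$ multiply $\mu$, and we must show that it equals $\Sigma$.

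Let $t\in\Sigma$. By uniqueness of the ergodic hyperfinite relation of infinite measure, $\mathcal H$ has an automorphism multiplying $\nu$ by $t$. Composing with an element of the full group, we arrange that it maps $Z_{(s,k)}$ onto $Z_{(ts,k)}$ for all $(s,k)\in I$. It then preserves the normalized distributions in rule 2. Applying it to all labels, and leaving the Gaussian fields unchanged, we get an automorphism of $\mathcal R$ that multiplies $\mu$ by $t$.

Conversely, let $\Delta$ be an automorphism of $\mathcal R$ that multiplies $\mu$ by $t$. Take $i'$ and $j$ from Lemma 3.3. Exchanging the roles of $\mathcal E$ and $\mathcal E'$, we also get $i''\in I$ and an assignment $j'$ from the $\mathcal E$-classes in $Y_{i''}$ to the $\mathcal E'$-classes in $Y'_{i'}$.

We claim that $j(j'(E))=E$ for almost every block $E\subseteq Y_{i''}$. Otherwise, on a non-null set of blocks, we could select the vertex of $E$ at which the block $j(j'(E))$ hangs. But a measure preserving relation with infinite classes, on a space of finite positive measure, has no measurable selector. This proves the claim, and in particular $i''=i$.

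The union of the classes $j'(E)$ is a non-null $\mathcal E'$-invariant subset of $Y'_{i'}$, so it is conull there. Thus $j'$ is a bijection between the $\mathcal E$-classes in $Y_i$ and the $\mathcal E'$-classes in $Y'_{i'}$.

The sets $E\sqcup j'(E)$ are the classes of a relation on the disjoint union $Y_i\sqcup Y'_{i'}$. This relation preserves the measure, because $E$ and $j'(E)$ lie in the same $\mathcal R$-class. Both $Y_i$ and $Y'_{i'}$ are complete sections. On each of them the relation comes from a free action of $\mathbf F_2$, so its cost there is twice the measure. Gaboriau's formula gives
$$1=\mu(Y_i)=\mu(Y'_{i'})=t\,m(i').$$
Therefore $t\in\Sigma$. $\square$

As the fundamental group is an invariant of stable isomorphism, varying $\Sigma$ gives the following.

**Corollary 3.5.** *There are continuum many pairwise not stably isomorphic factors $L^\infty(X)\rtimes\mathbf F_\infty$ that are solid and have the Haagerup property.*
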